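\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}

\newcommand*{\Rbb}{\mathbb{R}}
\newcommand*{\Acal}{\mathcal{A}}
\newcommand*{\Bcal}{\mathcal{B}}
\newcommand*{\Dcal}{\mathcal{D}}
\newcommand*{\Ecal}{\mathcal{E}}
\newcommand*{\Ncal}{\mathcal{N}}
\newcommand*{\Qcal}{\mathcal{Q}}
\newcommand*{\Scal}{\mathcal{S}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\Om}{\Omega}
\newcommand*{\dOm}{{\partial\Omega}}
\newcommand*{\dd}{{\mathrm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\capa}{cap}

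\begin{document}

\title[Trace and extension theorems on arbitrary sets]{Trace and linear extension theorems\\ for Sobolev-type functions on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E35; Secondary 46E36, 30L99, 31C45, 31E05.}
\keywords{trace, linear extension, Haj\l asz space, Newtonian space, Besov space, capacity, equilibrium measure, sparse family.}

\begin{abstract}
Traces of first-order Sobolev functions on arbitrary subsets of a complete doubling metric measure space are studied. For every $1<p<\infty$, the trace operator is shown to have a linear right inverse whose norm is bounded in terms of $p$ and the doubling constant. The trace space is described by an explicit maximal function built from equilibrium measures. No regularity, thickness or porosity of the set is assumed. Traces may be taken quasi-everywhere, or almost everywhere with respect to any measure that vanishes on sets of zero capacity. In particular, this solves the trace problem for $W^{1,p}(\Rbb^n)$ on arbitrary closed sets in the range $1<p\le n$. For $p>1$, it also removes the John condition and the codimension hypothesis from a trace theorem of Mal\'y. His question on Besov smoothness of traces is answered as well.
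\end{abstract}

\maketitle

\section{Introduction and Overview}

A boundary value problem with a $p$-energy can only be posed once one knows which data are traces of Sobolev functions. Given a set $F$, one would like to recognize these data, to compute their trace norm from their values, and to extend them by a bounded linear operator.

For a hyperplane in $\Rbb^n$, all of this goes back to Gagliardo~\cite{Gag}, and for Ahlfors regular sets to Jonsson--Wallin~\cite{JW}. In the metric setting, Mal\'y~\cite[Theorem~1.1]{Mal} considered a John domain $\Om$ with compact closure that is doubling and admits a $p$-Poincar\'e inequality. He proved that if $\dOm$ carries an Ahlfors codimension-$\theta$ regular measure with $\theta<p$, then the trace maps $N^{1,p}(\Om)$ onto $B^{1-\theta/p}_{p,p}(\dOm)$ and has a bounded linear right inverse. See \cite{GS,SS} for related results on regular sets. Mal\'y also showed that surjectivity onto the Besov space can fail when the codimension varies along the boundary.

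For irregular sets, Shvartsman~\cite{Shv} settled the case of $W^{1,p}(\Rbb^n)$ with $p>n$. Tyulenev--Vodop'yanov~\cite{TV} treated $1<p\le n$ for sets whose $d$-dimensional Hausdorff content, for some $d>n-p$, is uniformly large at all locations and scales. Tyulenev~\cite{Tyu2} carried this over to metric spaces, where the hypothesis becomes lower codimension-$\theta$ content regularity with $\theta<p$. For general compact sets in $\Rbb^n$, he obtained a description and a linear extension with a loss of integrability, from traces of $W^{1,p}$ into $W^{1,p-\eps}$, see~\cite{Tyu1}. The problem without loss is Problem~A of~\cite{Tyu1}. In metric spaces it is posed in~\cite{Tyu2} as the \emph{sharp trace problem} and, for traces with respect to a measure, as the \emph{$\mathfrak m$-trace problem}. To our knowledge, these have remained open even in $\Rbb^n$.

The aim of this paper is to solve these problems with no assumption on the set. Let $(X,\dd,\mu)$ be a complete metric space with a doubling measure and let $1<p<\infty$. We work with the Haj\l asz space $M^{1,p}(X)$. It equals $W^{1,p}(\Rbb^n)$ when $X=\Rbb^n$, and it equals the Newtonian space $N^{1,p}(X)$ when $X$ admits a $p$-Poincar\'e inequality. Every $u\in M^{1,p}(X)$ has a Lebesgue value $u^*(x)$ \emph{quasi-everywhere} (q.e.), that is, outside a set of zero capacity.

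To cover all notions of trace at once, we fix a $\sigma$-ideal $\Ncal$ of subsets of $X$ that contains the sets of zero capacity. The main examples are
\[
 \Ncal_F=\{N: N\cap F\text{ has zero capacity}\}\quad\text{and}\quad \Ncal_\nu=\{N:\nu(N)=0\},
\]
where $F\subset X$ is any set and $\nu$ is any Borel regular measure that vanishes on sets of zero capacity. The \emph{trace} $\Tr u$ is the class of $u^*$ modulo equality $\Ncal$-a.e. The trace space carries the quotient norm $\|f\|_{\Tr}=\inf\{\|u\|_{M^{1,p}(X)}:\Tr u=f\}$.

\begin{thm}\label{thm:ext}
For every such $\Ncal$, there is a linear operator $\Ext$ from the trace space into $M^{1,p}(X)$ such that
\[
 \Tr\Ext f=f\quad\text{and}\quad \|\Ext f\|_{M^{1,p}(X)}\le C\|f\|_{\Tr},
\]
where $C$ depends only on $p$ and the doubling constant.
\end{thm}

The operator is constructed in Section~\ref{sec:ext}. Taking $F=\Rbb^n\setminus\Om$, we see for instance that $W^{1,p}_0(\Om)$ is complemented in $W^{1,p}(\Rbb^n)$ for every open set $\Om$. The restriction $p>1$ is necessary for $W^{1,p}$, because the trace of $W^{1,1}$ on a hyperplane has no bounded linear right inverse by Peetre~\cite{Pee}.

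Next, let $F$ be closed and $\Ncal=\Ncal_F$. We use finitely many adjacent systems of dyadic cubes $Q$ of side $\ell(Q)\le1$. Section~\ref{sec:cap} attaches to each cube a number $\gamma_Q\in[0,1)$, where $\gamma_Q^{p-1}$ is the relative dyadic capacity of $F$ in $Q$. If $\gamma_Q>0$, it also attaches a normalized equilibrium measure $\omega_Q$, carried by $F\cap\overline Q$. Using only cubes with $\gamma_Q>0$, put
\[
 a_Q(f)=\int f\,d\omega_Q,\qquad
 f^\sharp(x)=\sup_{Q\ni x}\frac{\gamma_Q}{\ell(Q)}\biggl(\int|f-a_Q(f)|^p\,d\omega_Q\biggr)^{1/p},\quad x\in X.
\]

\begin{thm}\label{thm:char}
Let $F\subset X$ be closed. A Borel function $f:F\to\Rbb$ agrees q.e.\ on $F$ with $u^*$ for some $u\in M^{1,p}(X)$ if and only if
\[
 \Bcal(f):=\biggl(\sum_{\ell(Q)=1}\mu(Q)\gamma_Q^{p-1}\int|f|^p\,d\omega_Q\biggr)^{1/p}+\|f^\sharp\|_{L^p(\mu)}<\infty
\]
and, for q.e.\ $x\in F$, we have $a_Q(f)\to f(x)$ as $\ell(Q)\to0$ with $x\in Q$. In that case $\|f\|_{\Tr}\approx\Bcal(f)$, with constants that depend only on $p$ and the doubling constant.
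\end{thm}

The convergence condition is automatic for continuous $f$. A condition of the same kind appears in~\cite{Tyu2}. Theorem~\ref{thm:char} is proven in Section~\ref{sec:char}, together with its counterpart for an arbitrary $\Ncal$, Theorem~\ref{thm:chargen}.

For a domain $\Om$, we use the space $\overline\Om$ with the measure $\mu\lfloor_\Om$. Then $u^*(z)$ is defined by $\fint_{B(z,r)\cap\Om}|u-u^*(z)|\,d\mu\to0$, which is the notion of trace used in~\cite{Mal}.

\begin{thm}\label{thm:domain}
Let $\Om$ be a domain in a metric measure space such that $\mu\lfloor_\Om$ is doubling.
\begin{enumerate}
\item Let $p>1$, let $\overline\Om$ be complete and let $\Om$ admit a $p$-Poincar\'e inequality. Then Theorems~\ref{thm:ext} and~\ref{thm:char} hold for traces of $N^{1,p}(\Om)$ on $\dOm$. If $\dOm$ carries an Ahlfors codimension-$\theta$ regular measure $\nu$ with $0<\theta<p$, then $\Tr:N^{1,p}(\Om)\to B^{1-\theta/p}_{p,p}(\nu)$ is a bounded surjection with a bounded linear right inverse.
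\item Let $p\ge1$ and $0<\theta<p$. If a measure $\nu$ on $F\subset\overline\Om$ satisfies the upper codimension-$\theta$ bound~\eqref{eq:upper}, then $\Tr:M^{1,p}(\Om)\to B^{1-\theta/p}_{p,p}(\nu)$ is bounded.
\end{enumerate}
\end{thm}

In~(1), the constants also depend on those in the Poincar\'e inequality. This part contains the case $p>1$ of \cite[Theorem~1.1]{Mal}, now without the John condition. Part~(2) gives a positive answer to the open problem stated after \cite[Theorem~1.2]{Mal}. We add nothing to the case of $N^{1,1}$ on uniform domains. We also keep the global doubling condition of~\cite{Mal}, whereas \cite{Tyu2} allows a uniformly local one.

Let us indicate the origin of the tools. Capacities and equilibrium measures on dyadic trees, including the recursion in Lemma~\ref{lem:rec}, come from nonlinear potential theory on trees, see \cite{AL,ARSW}. Linear extension from the leaves of a weighted tree was studied by Fefferman--Klartag~\cite{FK}. Yang--Yuan--Zhao~\cite[Theorem~2.1]{YYZ} recently obtained it for all finite weighted trees, and applied it to $\dot W^{2,p}(\Rbb^2)$. They combine the equilibrium measure with Hardy's inequality, and Lemma~\ref{lem:hardy} below rests on the same mechanism. Building the extension by successive corrections, and measuring traces by a Calder\'on-type maximal function, are ideas used in~\cite{Tyu1,Tyu2}.

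A theorem on trees does not suffice here, for two reasons. First, the energy on the dyadic tree is an $\ell^p$ sum over all scales, which diverges even for smooth functions; the Sobolev norm involves a supremum over scales instead. Second, cubes that are neighbors in $X$ can be far apart in the tree and can have very different capacities. We handle the first difficulty by correcting only at cubes where $\gamma_Q/\ell(Q)$ attains a record. Away from the regions where the set is uniformly thick, these cubes form a sparse family, a fact in the spirit of Wolff's inequality~\cite{HW}. We handle the second by making every correction a convex combination, so that neighbors can only strengthen the damping of earlier errors.

Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:cap} introduces the equilibrium measures and proves the direct trace estimate. The principal cubes are selected in Section~\ref{sec:principal}. Sections~\ref{sec:ext} and~\ref{sec:char} contain the proofs of Theorems~\ref{thm:ext} and~\ref{thm:char}, and Section~\ref{sec:besov} deals with Besov spaces and domains.

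\section{Preliminaries \& Sobolev-type functions}\label{sec:prelim}

Until Section~\ref{sec:besov}, $X$ is complete, $\mu$ is a doubling Borel regular measure that is positive and finite on balls, and $1<p<\infty$ with conjugate exponent $p'$. Constants in $\lesssim$ and $\approx$ depend only on $p$ and the doubling constant. We write $u_A=\fint_Au\,d\mu$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\mu)}$. The non-centered maximal operator $M$ is bounded on $L^q(\mu)$ for every $q>1$.

\subsection*{Haj\l asz functions and polar sets}
A function $u\in L^p(\mu)$ lies in $M^{1,p}(X)$ if it has a \emph{Haj\l asz gradient} $g\in L^p(\mu)$, meaning that
\[
 |u(x)-u(y)|\le\dd(x,y)(g(x)+g(y))
\]
for $x,y$ outside a $\mu$-null set. We abbreviate $\|u\|=\|u\|_{M^{1,p}(X)}=\|u\|_p+\inf_g\|g\|_p$. If $X$ admits a $p$-Poincar\'e inequality, then $N^{1,p}(X)=M^{1,p}(X)$ with equivalent norms, see \cite{KZ} and \cite[Chapter~12]{HKST}. The capacity of a set $N$ is the infimum of $\|u\|^p$ over all $u$ with $u\ge1$ a.e.\ on a neighborhood of $N$. Under a $p$-Poincar\'e inequality it is comparable to the Newtonian capacity, since the latter is an outer capacity~\cite[Theorem~5.31]{BB}.

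For a Borel function $g:X\to[0,\infty]$, define
\[
 I_g(x,s)=\int_0^s\inf_{B(x,r)}g\,dr,\qquad \rho_g(x,y)=I_g(x,\dd(x,y))+I_g(y,\dd(x,y)).
\]
The integrand is non-increasing in $r$. Hence $I_g(x,Cs)\le CI_g(x,s)$ for $C\ge1$, and
\begin{equation}\label{eq:Ibasic}
 I_g(x,s)\le sg(x),\qquad s\,g_{B(x,s)}\le I_{Mg}(x,s).
\end{equation}
The inclusion $B(y,r)\subset B(x,\dd(x,y)+r)$ gives
\[
 I_g(x,\dd(x,y)+s)\le I_g(x,\dd(x,y))+I_g(y,s).
\]
It follows that $\rho_g$ is a finite pseudometric on $Y_g=\{x:I_g(x,1)<\infty\}$, and that $I_g(\cdot,1)$ is $1$-Lipschitz with respect to it. A set is called \emph{polar} if it is disjoint from $Y_g$ for some $g\in L^p(\mu)$. Polar sets are $\mu$-null and form a $\sigma$-ideal. The first assertion below is well known, cf.~\cite{KL}.

\begin{lem}\label{lem:leb}
Every $u\in M^{1,p}(X)$ has Lebesgue points outside a polar set. A set is polar if and only if it has zero capacity.
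\end{lem}
\begin{proof}
Let $g$ be a Haj\l asz gradient of $u$ and $B_k=B(x,2^{-k})$. Then
\[
 \sum_{k\ge0}\fint_{B_k}|u-u_{B_k}|\,d\mu\lesssim\sum_{k\ge0}2^{-k}g_{B_k}\lesssim I_{Mg}(x,1),
\]
so every point of $Y_{Mg}$ is a Lebesgue point. If $N$ has zero capacity, a sum of non-negative test functions of small norms has averages tending to infinity at every point of $N$. Thus $N$ is polar. Conversely, if $g\in L^p(\mu)$, then $v=I_g(\cdot,1)\le g$ has Haj\l asz gradient $g$. It is lower semicontinuous, because $v(z)\ge\int_t^1\inf_{B(x,r)}g\,dr$ when $\dd(x,z)<t$. The test functions $v/j$, $j\to\infty$, show that $X\setminus Y_g$ has zero capacity.
\end{proof}

\begin{lem}\label{lem:mcshane}
Let $g\in L^p(\mu)$, $A\subset X$ and $f:A\to\Rbb$. Suppose that $|f(x)|\le I_g(x,1)$ and $|f(x)-f(y)|\le\rho_g(x,y)$ for all $x,y\in A$. Then there is $u\in M^{1,p}(X)$ with $\|u\|\le2\|g\|_p$ and $u^*=f$ q.e.\ on $A$.
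\end{lem}
\begin{proof}
Extend $f$ from $A\cap Y_g$ to a $1$-Lipschitz function on $(Y_g,\rho_g)$ by McShane's formula, and truncate it at the levels $\pm I_g(\cdot,1)$. The result $u$ satisfies $|u|\le g$ and has Haj\l asz gradient $g$. It is measurable, being Lipschitz on each set $\{g\le j\}$. By~\eqref{eq:Ibasic}, for $x\in Y_g$,
\[
 \fint_{B(x,r)}|u-u(x)|\,d\mu\le I_g(x,r)+I_{Mg}(x,r).
\]
The right-hand side tends to $0$ as $r\to0$ whenever $x\in Y_g\cap Y_{Mg}$.
\end{proof}

\subsection*{Dyadic cubes and sparse families}
Put $\delta=1/100$. By Hyt\"onen--Kairema \cite[Theorems~2.2 and~4.1]{HK}, there are boundedly many \emph{dyadic systems} $\Dcal=\bigcup_{k\ge0}\Dcal_k$ with the following properties. Each $\Dcal_k$ is a Borel partition of $X$, and $\Dcal_{k+1}$ refines $\Dcal_k$. Each $Q\in\Dcal_k$ satisfies $B(x_Q,c\ell(Q))\subset Q\subset B(x_Q,C\ell(Q))$, where $\ell(Q)=\delta^k$. Finally,
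\begin{equation}\label{eq:adj}
 \text{if $0<\dd(x,y)\le c$, then $x,y\in Q$ for a cube $Q$ of one of the systems with $\ell(Q)\lesssim\dd(x,y)$.}
\end{equation}
(The cited theorem bounds $\diam Q$. To bound $\ell(Q)$, pass to a child for as long as it coincides with $Q$ as a set.) Only Section~\ref{sec:char} needs more than one system, so we now fix $\Dcal$.

A cube is always labeled by its generation. We write $R\prec Q$ if $R$ is a proper descendant of $Q$, and $\hat Q$ for the parent of $Q$. Cubes of $\Dcal_0$ are called \emph{top} cubes. Put
\[
 Q^\circ=\{x:\dist(x,Q)\le\ell(Q)\},\qquad Q^*=\{x:\dist(x,Q)<3\ell(Q)\},\qquad w_Q=\frac{\mu(Q)}{\ell(Q)^p}.
\]
Then $Q^*\subset(\hat Q)^\circ$ and $w_Q\approx w_{\hat Q}$.

A \emph{ray} is a sequence $\xi=(Q_k)_{k\ge0}$ with $Q_k\in\Dcal_k$ and $Q_{k+1}\prec Q_k$. Its \emph{endpoint} $\pi\xi$ is the only point of $\bigcap_k\overline{Q_k}$. The cubes $Q_k(x)\in\Dcal_k$ containing $x$ form a ray $\xi_x$ with endpoint $x$.

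All sequences $b=(b_Q)_{Q\in\Dcal}$ below are non-negative. For these, let
\[
 Gb(x)=\sup_{Q\ni x}\frac{b_Q}{\ell(Q)},\qquad \|b\|_*=\|Gb\|_p,\qquad \|b\|_w^p=\sum_Qw_Qb_Q^p,\qquad S_Qb(\xi)=\sum_{R\in\xi,\,R\preceq Q}b_R.
\]
Clearly $\|b\|_*\le\|b\|_w$. The doubling condition yields
\begin{equation}\label{eq:near}
 b_Q\lesssim\ell(Q)\,MGb(x)\quad\text{whenever }\dist(x,Q)\lesssim\ell(Q).
\end{equation}
So $\|b\|_*$ grows at most by a constant factor if each $b_Q$ is replaced by the sum of the entries at nearby cubes of comparable size. Another consequence of~\eqref{eq:near} is
\begin{equation}\label{eq:raysum}
 S_Qb(\xi)\lesssim I_{MGb}(\pi\xi,\ell(Q)),\qquad Q\in\xi.
\end{equation}

A family $\Scal\subset\Dcal$ is \emph{sparse} if there are measurable sets $E_Q\subset B(x_Q,C\ell(Q))$, $Q\in\Scal$, with $\mu(E_Q)\gtrsim\mu(Q)$ and $\sum_Q\chi_{E_Q}\lesssim1$. If $b$ vanishes outside a sparse family, then
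\begin{equation}\label{eq:sparse}
 \|b\|_w+\biggl\|\sum_Q\frac{b_Q}{\ell(Q)}\chi_{Q^*}\biggr\|_p\lesssim\|b\|_*.
\end{equation}
Indeed, \eqref{eq:near} gives $w_Qb_Q^p\lesssim\int_{E_Q}(MGb)^p\,d\mu$. For $0\le h\in L^{p'}(\mu)$, it also gives
\[
 \frac{b_Q}{\ell(Q)}\int_{Q^*}h\,d\mu\lesssim\int_{E_Q}MGb\cdot Mh\,d\mu.
\]
It remains to sum over $Q$ and use duality.

We call $b$ \emph{regular} if there is a sparse family $\Acal\supset\Dcal_0$ such that $b_Q=\delta b_{\hat Q}$ for $Q\notin\Acal$. In that case we write $\bar b=b\chi_\Acal$. By~\eqref{eq:sparse} and by summing geometric series,
\begin{equation}\label{eq:regular}
 \|\bar b\|_w\lesssim\|b\|_*\quad\text{and}\quad S_Qb(\xi)\le2b_Q+2S_Q\bar b(\xi),\quad Q\in\xi.
\end{equation}

\begin{lem}\label{lem:regular}
Every $b$ with $\|b\|_*<\infty$ has a regular majorant $\tilde b$ with $\|\tilde b\|_*\lesssim\|b\|_*$.
\end{lem}
\begin{proof}
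This is the usual stopping time for $g=Gb$. Let $\Acal$ contain $\Dcal_0$ and, along with each $A$, the maximal cubes $A'\prec A$ with $g_{A'}>2g_A$. These cubes cover at most half of $A$, so $\Acal$ is sparse. Set $\tilde b_Q=2\ell(Q)g_A$, where $A$ is the smallest cube of $\Acal$ with $A\succeq Q$. Then $b_Q\le\ell(Q)g_Q\le\tilde b_Q$ and $G\tilde b\lesssim Mg$.
\end{proof}

\begin{lem}\label{lem:polar}
If $\|b\|_*<\infty$, then the endpoints of the rays with $\sum_{Q\in\xi}b_Q=\infty$ form a polar set. Conversely, if $N$ is polar, there is $b$ with $\|b\|_w<\infty$ such that $\sum_{Q\in\xi}b_Q=\infty$ whenever $\pi\xi\in N$.
\end{lem}
\begin{proof}
The first claim follows from~\eqref{eq:raysum}. If $N\cap Y_g=\emptyset$, let $b_Q=\ell(Q)g_{Q^*}$. Then $Gb\lesssim Mg$ and $I_g(\pi\xi,1)\lesssim\sum_{Q\in\xi}b_Q$. Pass to a regular majorant and apply~\eqref{eq:regular}.
\end{proof}

For a top cube $Q$ we use the convention $u_{\hat Q}=0$. We also write $u(\xi)=u^*(\pi\xi)$.

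\begin{lem}\label{lem:control}
For $u\in M^{1,p}(X)$, there is a regular $b$ with $\|b\|_*\lesssim\|u\|$ such that $|u_Q-u_R|\le b_Q$ whenever $R=\hat Q$, or $\ell(R)=\ell(Q)$ and $\dist(R,Q)\le3\ell(Q)$. If $\pi\xi$ is a Lebesgue point of $u$, then $u_Q\to u(\xi)$ along $\xi$, and $|u(\xi)-u_Q|\le S_Qb(\xi)$ for $Q\in\xi$.
\end{lem}
\begin{proof}
Let $g$ be a Haj\l asz gradient with $\|g\|_p\le2\|u\|$. Take a regular majorant of the sequence $C\ell(Q)(g+|u|)_{B(x_Q,C\ell(Q))}$, with $C$ large. The last claims follow from doubling and telescoping.
\end{proof}

\section{Equilibrium measures and the direct trace estimate}\label{sec:cap}

Fix the $\sigma$-ideal $\Ncal$. For a cube $Q$ and a set $A\subset X$, define
\[
 \capa_Q(A)=\inf\bigl\{\|b\|_w^p: S_Qb(\xi_x)\ge1\text{ for $\Ncal$-a.e.\ }x\in A\cap Q\bigr\}.
\]
This is monotone in $A$, and it is subadditive, as one sees by taking the maximum of two sequences. Put $c_Q=\capa_Q(X)\le w_Q$, and define $\gamma_Q$, $\phi_Q$ and $\tau_Q$ by
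\[
 c_Q=w_Q\gamma_Q^{p-1},\qquad \phi_Q=\prod_{T\succ Q}(1-\gamma_T),\qquad \tau_Q=\gamma_Q\phi_Q.
\]
We call $Q$ \emph{active} if $c_Q>0$. Along a ray, $\tau_{Q_k}=\phi_{Q_k}-\phi_{Q_{k+1}}$.

\begin{lem}\label{lem:rec}
The infimum defining $c_Q$ is attained, and
\begin{equation}\label{eq:rec}
 c_Q=(1-\gamma_Q)^{p-1}\sum_{\hat R=Q}c_R,\qquad 1-\gamma_Q\gtrsim1,\qquad \gamma_{\hat Q}\gtrsim\gamma_Q.
\end{equation}
For $\Ncal$-a.e.\ $x$, all cubes $Q_k(x)$ are active and $\phi_{Q_k(x)}\to0$ as $k\to\infty$.
\end{lem}
\begin{proof}
The admissible sequences form a convex set. It is closed with respect to $\|\cdot\|_w$: if $\sum_j\bigl\||b^j-b|\bigr\|_w<\infty$, then $S_Qb^j(\xi_x)\to S_Qb(\xi_x)$ q.e.\ by Lemma~\ref{lem:polar}. By uniform convexity, there is a unique minimizer. In particular, inactive cubes belong to $\Ncal$.

Let $\sigma=\sum_{\hat R=Q}c_R$. If $b_Q=s\in[0,1]$ is prescribed, the least possible energy is $w_Qs^p+(1-s)^p\sigma$. It is attained by using $1-s$ times the minimizers of the children. The optimal $s$ satisfies $w_Qs^{p-1}=(1-s)^{p-1}\sigma$, and the minimum equals $w_Qs^{p-1}$. Hence $s=\gamma_Q$, which gives the identity in~\eqref{eq:rec}. Since $\sigma\le\delta^{-p}w_Q$, we have $\gamma_Q\le\delta^{-p'}(1-\gamma_Q)$, and both inequalities follow.

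By induction, the minimizer for a top cube has the entries $\tau_Q$. Its admissibility says that $1\le\sum_k\tau_{Q_k(x)}=1-\lim_k\phi_{Q_k(x)}$ for $\Ncal$-a.e.\ $x$ in that cube.
\end{proof}

By~\eqref{eq:rec}, the numbers
\begin{equation}\label{eq:omega}
 \omega(Q)=c_Q\phi_Q^{p-1}=w_Q\tau_Q^{p-1}
\end{equation}
are additive over children. So they define a Borel measure $\omega$ on the space of rays, which gives mass $\omega(Q)$ to the set of rays through $Q$. Almost every ray consists of active cubes. We write $\fint_Q\cdots d\omega$ for the mean over the rays through $Q$, and quantities involving it are set to zero if $Q$ is inactive. The measure $\omega_Q$ of the introduction is the image of this mean under $\pi$. If $\Ncal=\Ncal_F$ with $F$ closed, then every active cube meets $F$, so $\omega_Q$ is carried by $F\cap\overline Q$.

Along a ray of active cubes, H\"older's inequality gives $(S_Qb)^p\le\phi_Q^{p-1}\sum_{R\in\xi,R\preceq Q}\tau_R^{1-p}b_R^p$. Integrating and using~\eqref{eq:omega}, we obtain
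\begin{equation}\label{eq:holder}
 c_Q\fint_Q(S_Qb)^p\,d\omega\le\sum_{R\preceq Q}w_Rb_R^p.
\end{equation}
In view of Lemma~\ref{lem:polar}, $\omega$-a.e.\ ray therefore ends outside any given polar set. Thus $u(\xi)$ is defined $\omega$-a.e.\ for $u\in M^{1,p}(X)$.

\begin{lem}\label{lem:hardy}
For every sequence $b$ and all non-negative Borel functions $h_T$ on the space of rays,
\begin{align}
 \sum_Qw_Q\gamma_Q^p\fint_Q(S_Qb)^p\,d\omega&\lesssim\|b\|_w^p,\label{eq:H1}\\
 \sum_Qw_Q\gamma_Q^p\fint_Q\biggl(\sum_{T\succ Q}\frac{\phi_Q}{\phi_T}h_T\biggr)^pd\omega&\lesssim\sum_Tw_T\fint_Th_T^p\,d\omega.\label{eq:H2}
\end{align}
\end{lem}
\begin{proof}
Fix a ray $\xi=(Q_k)$ of active cubes and write $\phi_k,\tau_k$ for $\phi_{Q_k},\tau_{Q_k}$. Identify a sequence $y$ with the step function equal to $y_k$ on the interval $(\phi_{k+1},\phi_k]$, whose length is $\tau_k$. Then
\[
 (Hy)_k=\frac1{\phi_k}\sum_{j\ge k}\tau_jy_j
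\]
is dominated on that interval by the one-dimensional non-centered maximal function of $y$. So $H$ is bounded on $\ell^p(\tau)$ and on $\ell^{p'}(\tau)$. Hence its adjoint $(H^*y)_k=\sum_{j\le k}\tau_jy_j/\phi_j$ is bounded on $\ell^p(\tau)$. Apply $H$ to $y_j=b_{Q_j}/\tau_j$ and $H^*$ to $y_j=h_{Q_j}(\xi)/\tau_j$, and integrate the resulting inequalities with respect to $\omega$. The identities $\omega(Q)\tau_Q=w_Q\gamma_Q^p\phi_Q^p$ and $\omega(Q)\tau_Q^{1-p}=w_Q$ turn them into \eqref{eq:H1} and~\eqref{eq:H2}.
\end{proof}

For a general $\Ncal$, it is not clear that the values $u(\xi)$ are determined $\omega$-a.e.\ by $\Tr u$. To prove this, we define the \emph{capacitary median} of an arbitrary function $f$ in an active cube $Q$ by
\[
 m_Q(f)=\inf\{s\in\Rbb:\capa_Q(\{f>s\})\le c_Q/2\}.
\]
It depends only on the class of $f$ modulo $\Ncal$.

\begin{pro}\label{pro:trace}
Let $u\in M^{1,p}(X)$ and $\beta_Q=\bigl(\fint_Q|u-u_Q|^p\,d\omega\bigr)^{1/p}$. Then
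\begin{equation}\label{eq:trace}
 \|u\|_{L^p(\omega)}+\|(\gamma_Q\beta_Q)\|_*\lesssim\|u\|.
\end{equation}
Moreover, $\beta_Q\to0$ and $m_Q(u^*)\to u(\xi)$ along $\omega$-a.e.\ ray $\xi$, and also along $\xi=\xi_x$ for $\Ncal$-a.e.\ $x$.
\end{pro}
\begin{proof}
Take $b$ from Lemma~\ref{lem:control}. By~\eqref{eq:regular}, for the rays through $Q$ that end at Lebesgue points,
\begin{equation}\label{eq:split}
 |u(\xi)-u_Q|\le2b_Q+2S_Q\bar b(\xi).
\end{equation}
Hence \eqref{eq:H1} gives $\|(\gamma_Q\beta_Q)\|_*\lesssim\|b\|_*+\|\bar b\|_w\lesssim\|u\|$. If $Q$ is a top cube, then $|u_Q|\le b_Q=\bar b_Q$ and $\omega(Q)=c_Q$. So $|u(\xi)|\lesssim S_Q\bar b(\xi)$, and summing \eqref{eq:holder} over top cubes completes the proof of~\eqref{eq:trace}.

For active $Q$, let $\Delta_Q^p=c_Q^{-1}\sum_{R\preceq Q}w_R\bar b_R^p$. By \eqref{eq:holder} and~\eqref{eq:split}, $\beta_Q\le2b_Q+2\Delta_Q$. Let $A=\{|u^*-u_Q|>2b_Q+6\Delta_Q\}$. By~\eqref{eq:split}, $S_Q\bar b(\xi_x)>3\Delta_Q$ for q.e.\ $x\in A\cap Q$. If $\Delta_Q=0$, then $A\cap Q$ is polar. Otherwise we test with $\bar b/(3\Delta_Q)$ restricted to the cubes $R\preceq Q$. In both cases, $\capa_Q(A)\le c_Q/3$. By subadditivity,
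\[
 |m_Q(u^*)-u_Q|\le2b_Q+6\Delta_Q.
\]
Along every ray that ends outside a certain polar set, $b_Q\to0$ and $u_Q\to u(\xi)$. It remains to show that $\Delta_Q\to0$.

Fix $\alpha>0$. Let $\Qcal_n$ consist of the maximal active cubes of generation at least $n$ with $\Delta_Q>\alpha$. Then
\[
 \sum_{Q\in\Qcal_n}c_Q\le\alpha^{-p}\sum_{\ell(R)\le\delta^n}w_R\bar b_R^p\to0\quad\text{as }n\to\infty.
\]
A ray with $\limsup\Delta_Q>\alpha$ meets every $\Qcal_n$. Since $\omega(Q)\le c_Q$, such rays form an $\omega$-null set. Let $b^n$ be the sum of the minimizers for the cubes of $\Qcal_n$, so that $\|b^n\|_w\to0$. Summing a subsequence, we obtain $b'$ with $\|b'\|_w<\infty$ and $\sum_{Q\ni x}b'_Q=\infty$ for $\Ncal$-a.e.\ $x$ such that $\limsup\Delta_{Q_k(x)}>\alpha$. By Lemma~\ref{lem:polar}, these points form a set in $\Ncal$.
\end{proof}

In particular, $a_Q(u)=\fint_Qu\,d\omega$ is a linear functional of $\Tr u$.

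\section{Principal cubes and damping estimates}\label{sec:principal}

\begin{df}
Let $\eps=1/(4p)$. A cube $Q$ is \emph{thick} if $\gamma_Q\ge\eps$, and \emph{thin} otherwise. Put
\[
 \kappa_Q=\frac{\min\{1,\gamma_Q/\eps\}}{\ell(Q)}.
\]
An active cube $Q$ is \emph{principal} if $\kappa_Q\ge\kappa_T$ for all $T\succ Q$. We set $\lambda_Q=\kappa_Q\ell(Q)$ if $Q$ is principal, and $\lambda_Q=0$ otherwise. A thick cube is \emph{solid} if it has a thick parent and all its children are thick. The family of principal cubes that are not solid is denoted by $\Ecal$.
\end{df}

Thick cubes and active top cubes are principal. We have $\lambda_Q\le\gamma_Q/\eps$, and $\lambda_Q=1$ exactly when $Q$ is thick. If $Q$ is active and $P$ is the smallest principal cube with $P\succeq Q$, then
\begin{equation}\label{eq:record}
 \kappa_P=\max_{T\succeq Q}\kappa_T,
\end{equation}
because any cube at which this maximum is attained is principal.

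\begin{lem}\label{lem:Esparse}
The family $\Ecal$ is sparse.
\end{lem}
\begin{proof}
For a thin cube $Q$, let $E(Q)$ be what remains of $Q$ after all principal cubes $P\prec Q$ are removed. We claim that $\mu(E(Q))\ge\mu(Q)/2$. This is clear if $Q$ is inactive. Otherwise, let $P_i$ be the maximal principal cubes with $P_i\prec Q$, and put $\kappa=\max_{T\succeq Q}\kappa_T\le1/\ell(Q)$.

If $Q\succeq S\succ P_i$, then $S$ is thin and $\kappa_S\le\kappa$ by~\eqref{eq:record}. So $\gamma_S\le\eps\ell(S)/\ell(Q)$, and
\[
 (\phi_{P_i}/\phi_Q)^{p-1}\ge(1-2\eps)^{p-1}\ge\tfrac12.
\]
Thus $\sum_i\omega(P_i)\le\omega(Q)$ yields $\sum_ic_{P_i}\le2c_Q$. On the other hand, $\gamma_Q\le\eps\kappa\ell(Q)$ and $\gamma_{P_i}\ge\eps\kappa\ell(P_i)$, whence
\[
 c_Q\le(\eps\kappa)^{p-1}\frac{\mu(Q)}{\ell(Q)},\qquad c_{P_i}\ge(\eps\kappa)^{p-1}\frac{\mu(P_i)}{\delta\ell(Q)}.
\]
Therefore $\sum_i\mu(P_i)\le2\delta\mu(Q)$, which proves the claim.

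Every $Q\in\Ecal$ falls into one of four classes, and it suffices to show that each class is sparse.
\begin{enumerate}
\item Top cubes. Take $E_Q=Q$.
\item Thin principal cubes. The sets $E_Q=E(Q)$ are pairwise disjoint.
\item Thick cubes $Q$ with a thin child $Q'$. Choose one such child and take $E_Q=E(Q')$. These sets are pairwise disjoint, because every thick cube $R\prec Q$ is disjoint from $E(Q')$.
\item Thick cubes $Q$ with a thin parent. Let $P$ be the smallest principal cube with $P\succ Q$. It belongs to class (2) or~(3). By \eqref{eq:record} and~\eqref{eq:rec}, $1/\ell(P)\ge\kappa_P\ge\kappa_{\hat Q}\gtrsim1/\ell(Q)$. So $P$ and $Q$ have comparable sizes, and each $P$ arises from boundedly many $Q$. Take $E_Q=E_P$.\qedhere
\end{enumerate}
\end{proof}

For $T\succ Q$, define the \emph{damping factor}
\[
 D(T,Q)=\prod_{T\succ S\succ Q}(1-\lambda_S).
\]
The next lemma shows that no damping is lost by discarding the non-principal cubes.

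\begin{lem}\label{lem:damp}
If $Q$ is active and $T\succ Q$, then $D(T,Q)\lesssim\phi_Q/\phi_T$. Consequently, for $\Ncal$-a.e.\ $x$ and every $T\ni x$, we have $D(T,Q_k(x))\to0$ as $k\to\infty$.
\end{lem}
\begin{proof}
We may assume that all $S$ with $T\succ S\succ Q$ are thin, since otherwise $D(T,Q)=0$. Group these cubes into blocks according to the smallest principal cube $P\succeq S$. By~\eqref{eq:record}, $\gamma_S\le\eps\lambda_P\ell(S)/\ell(P)$. So the product of $1-\gamma_S$ over the block of $P$ is at least
\[
 1-2\eps\lambda_P\ge\max\{1-\lambda_P,\tfrac12\}.
\]
Every block, except possibly the first, contains its cube $P$. Hence $\phi_Q/\phi_T\ge\frac12(1-\gamma_T)D(T,Q)$, and Lemma~\ref{lem:rec} gives both assertions.
\end{proof}

\begin{pro}\label{pro:key}
\begin{enumerate}
\item Let $h_T\ge0$ be Borel functions on the space of rays, with $h_T=0$ for $T$ outside a sparse family. Put
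\[
 H_T=\Bigl(\fint_Th_T^p\,d\omega\Bigr)^{1/p},\qquad y_Q=\lambda_Q\sum_{T\succ Q}D(T,Q)\fint_Qh_T\,d\omega.
\]
Then $\|y\|_*\lesssim\|H\|_*$.
\item For an arbitrary sequence $s$, the sequence $y_Q=\lambda_Q\sum_{T\succ Q}D(T,Q)s_T$ satisfies $\|y\|_*\lesssim\|s\|_*$.
\end{enumerate}
\end{pro}
\begin{proof}
(1) By Lemma~\ref{lem:damp}, Jensen's inequality, \eqref{eq:H2} and~\eqref{eq:sparse}, we have $\|y\|_*\le\|y\|_w\lesssim\|H\|_w\lesssim\|H\|_*$.

(2) By Lemma~\ref{lem:regular}, we may assume that $s$ is regular, with sparse family $\Acal$. Let $\Scal=\Acal\cup\Ecal$, which is sparse by Lemma~\ref{lem:Esparse}. Fix a cube $Q$ that is not a top cube. Let $T_0$ be its smallest thick proper ancestor, or its top ancestor if there is no thick one. Only the chain $T_0\succeq T\succ Q$ contributes to $y_Q$.

If $T_0=\hat Q$, the sum equals $s_{\hat Q}$. Otherwise, all cubes of the chain below $T_0$ are thin, and $T_0\in\Scal$. A cube $T\notin\Scal$ of the chain is then non-principal, so $D(T,Q)=D(\hat T,Q)$, and it satisfies $s_T=\delta s_{\hat T}$. Summing geometric series, we get in both cases
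\[
 y_Q\le s_{\hat Q}+2\lambda_Q\sum_{T\in\Scal,\,T\succ Q}D(T,Q)s_T.
\]
Now apply \eqref{eq:near} to the first term, and part~(1) with the constant functions $h_T=s_T\chi_\Scal(T)$ to the second.
\end{proof}

\section{Bounded linear extension}\label{sec:ext}

Let $\psi_Q=\min\{1,(2-\dist(\cdot,Q)/\ell(Q))_+\}$. For $k\ge0$ and $Q\in\Dcal_k$, define
\[
 \Lambda_k=\sum_{R\in\Dcal_k}\lambda_R\psi_R,\qquad \eta_Q=\frac{\lambda_Q\psi_Q}{\max\{1,\Lambda_k\}},\qquad \Theta_k=\sum_{R\in\Dcal_k}\eta_R=\min\{1,\Lambda_k\}.
\]
The sets $R^*$, $R\in\Dcal_k$, have bounded overlap. So $\eta_Q$ is $C\lambda_Q/\ell(Q)$-Lipschitz. Moreover, $0\le\eta_Q\le\lambda_Q$ and
\begin{equation}\label{eq:Theta}
 \Theta_k\ge\lambda_Q\quad\text{on }Q^\circ.
\end{equation}
Given $u\in M^{1,p}(X)$, write $a_Q=a_Q(u)$ and set
\begin{equation}\label{eq:Uk}
 U_{-1}=0,\qquad U_k=(1-\Theta_k)U_{k-1}+\sum_{Q\in\Dcal_k}\eta_Qa_Q.
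\end{equation}
By Proposition~\ref{pro:trace}, the functions $U_k$ depend only on $\Tr u$, and they do so linearly. Theorem~\ref{thm:ext} thus follows from the next proposition by setting $\Ext(\Tr u)=U$ and taking the infimum over all $u$ with the given trace.

\begin{pro}
The functions $U_k$ converge in $L^p(\mu)$ to some $U\in M^{1,p}(X)$. Moreover, $\|U\|\lesssim\|u\|$ and $U^*=u^*$ $\Ncal$-a.e.
\end{pro}
\begin{proof}
Let $b$ and $\beta$ be as in Lemma~\ref{lem:control} and Proposition~\ref{pro:trace}. Note that $|a_Q-u_Q|\le\beta_Q$ for active $Q$.

\emph{Step 1: the errors.} For $Q\in\Dcal_k$, let $e_Q=\sup_{Q^\circ}|U_k-u_Q|$, and put $e_{\hat Q}=0$ if $k=0$. By~\eqref{eq:Uk},
\[
 U_k-u_Q=(1-\Theta_k)(U_{k-1}-u_Q)+\sum_{R\in\Dcal_k}\eta_R(a_R-u_Q).
\]
Using \eqref{eq:Theta} and $Q^\circ\subset(\hat Q)^\circ$, we obtain
\[
 e_Q\le(1-\lambda_Q)e_{\hat Q}+s_Q,\qquad\text{where}\quad s_Q=2b_Q+\sum_{\substack{R\in\Dcal_k\\ \dist(R,Q)\le3\ell(Q)}}\lambda_R\beta_R.
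\]
Iteration yields
\begin{equation}\label{eq:error}
 e_{\hat Q}\le\sum_{T\succ Q}D(T,Q)s_T.
\end{equation}
By \eqref{eq:near} and~\eqref{eq:trace}, $\|s\|_*\lesssim\|u\|$.

\emph{Step 2: the corrections.} For $Q\in\Dcal_k$, let $z_Q=\lambda_Q\sup_{Q^*}|a_Q-U_{k-1}|$. Since $Q^*\subset(\hat Q)^\circ$, we have $z_Q\le\lambda_Q(\beta_Q+b_Q+e_{\hat Q})$. So \eqref{eq:trace}, \eqref{eq:error} and Proposition~\ref{pro:key}\,(2) give $\|z\|_*\lesssim\|u\|$. Define
\[
 g=MGz+\sum_{Q\in\Ecal}\frac{z_Q}{\ell(Q)}\chi_{Q^*}.
\]
Then $\|g\|_p\lesssim\|u\|$ by Lemma~\ref{lem:Esparse} and~\eqref{eq:sparse}. By~\eqref{eq:near},
\[
 |U_k-U_{k-1}|\le\sum_{Q\in\Dcal_k}z_Q\chi_{Q^*}\lesssim\delta^kg.
\]
Hence $U_k$ converges to a function $U$, both in $L^p(\mu)$ and pointwise on $\{g<\infty\}$, and
\begin{equation}\label{eq:tail}
 |U|\lesssim g,\qquad |U-U_k|\lesssim\delta^kg.
\end{equation}

\emph{Step 3: the gradient.} We claim that
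\begin{equation}\label{eq:lip}
 |U_k(x)-U_k(y)|\lesssim\dd(x,y)g(x)\quad\text{whenever }\dd(x,y)\le\delta^k.
\end{equation}
For $0\le j\le k$, formula \eqref{eq:Uk} gives
\[
 U_j(x)-U_j(y)=(1-\Theta_j(x))\bigl(U_{j-1}(x)-U_{j-1}(y)\bigr)+\sum_{Q\in\Dcal_j}\bigl(\eta_Q(x)-\eta_Q(y)\bigr)\bigl(a_Q-U_{j-1}(y)\bigr).
\]
If $\eta_Q(x)\ne\eta_Q(y)$, then both $x$ and $y$ lie in $Q^*$. Therefore
\[
 |U_k(x)-U_k(y)|\lesssim\dd(x,y)\sum_{j=0}^k\ \prod_{i=j+1}^k(1-\Theta_i(x))\sum_{Q\in\Dcal_j}\frac{z_Q}{\ell(Q)}\chi_{Q^*}(x).
\]
The cubes of $\Ecal$ contribute at most $g(x)$ to the double sum. All other cubes with $z_Q\ne0$ are solid. If there is a solid cube $Q$ of generation at most $k$ with $x\in Q^*$, let $n$ be the last such generation. Then $\hat Q$ is thick and $x\in(\hat Q)^\circ$, so $\Theta_{n-1}(x)=1$ by~\eqref{eq:Theta}. Thus the products vanish for $j\le n-2$. The solid cubes of generations $n-1$ and $n$ contribute at most $C\,MGz(x)$ by~\eqref{eq:near}. This proves~\eqref{eq:lip}.

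If $\delta^{k+1}<\dd(x,y)\le\delta^k$ for some $k\ge0$, then \eqref{eq:tail} and \eqref{eq:lip} give $|U(x)-U(y)|\lesssim\dd(x,y)(g(x)+g(y))$. For $\dd(x,y)>1$, the same follows from $|U|\lesssim g$. Hence $\|U\|\lesssim\|g\|_p\lesssim\|u\|$.

\emph{Step 4: the trace.} Use \eqref{eq:tail}, and \eqref{eq:lip} with the roles of $x$ and $y$ exchanged. Together with~\eqref{eq:Ibasic}, they give
\[
 \fint_{B(x,\delta^k)}|U(y)-U_k(x)|\,d\mu(y)\lesssim\delta^kg_{B(x,\delta^k)}\le I_{Mg}(x,\delta^k).
\]
So $U_k(x)\to U^*(x)$ for q.e.\ $x$. On the other hand, \eqref{eq:error} shows that
\[
 |U_k(x)-u_{Q_k(x)}|\le\sum_{j=0}^kD(Q_j(x),Q_{k+1}(x))\,s_{Q_j(x)}.
\]
By Lemma~\ref{lem:polar}, $\sum_js_{Q_j(x)}<\infty$ for q.e.\ $x$. By Lemma~\ref{lem:damp} and dominated convergence, the right-hand side tends to $0$ for $\Ncal$-a.e.\ $x$. Since $u_{Q_k(x)}\to u^*(x)$ q.e., we conclude that $U^*=u^*$ $\Ncal$-a.e.
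\end{proof}

\section{Intrinsic description of the trace space}\label{sec:char}

We now use all the dyadic systems $\Dcal^t$, marking the objects attached to $\Dcal^t$ by a superscript when necessary. For $h\in L^p(\omega)$, put
\[
 a_Q(h)=\fint_Qh\,d\omega,\qquad h^\sharp(x)=\sup_{Q\ni x}\frac{\gamma_Q}{\ell(Q)}\biggl(\fint_Q|h-a_Q(h)|^p\,d\omega\biggr)^{1/p},\qquad [h]=\|h\|_{L^p(\omega)}+\|h^\sharp\|_p.
\]
If $h\notin L^p(\omega)$, we let $[h]=\infty$.

\begin{pro}\label{pro:suff}
Let $f:X\to\Rbb$. Suppose that for each $t$ there is $h^t\in L^p(\omega^t)$ with $[h^t]<\infty$ and
\begin{equation}\label{eq:conv}
 \lim_{k\to\infty}a_{Q^t_k(x)}(h^t)=f(x)\quad\text{for $\Ncal$-a.e.\ }x.
\end{equation}
Then $f$ is a trace and $\|f\|_{\Tr}\lesssim\sum_t[h^t]$.
\end{pro}
\begin{proof}
Fix $t$ and drop it from the notation. Write $a_Q=a_Q(h)$. Define
\[
 V_Q=(1-\lambda_Q)V_{\hat Q}+\lambda_Qa_Q,\qquad v_Q=|V_Q-V_{\hat Q}|,
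\]
where $V_{\hat Q}=0$ for top cubes. Let $D_0(Q)=\prod_{S\succ Q}(1-\lambda_S)$. Then
\begin{equation}\label{eq:V}
 V_{\hat Q}=\sum_{T\succ Q}D(T,Q)\lambda_Ta_T,\qquad D_0(Q)+\sum_{T\succ Q}D(T,Q)\lambda_T=1.
\end{equation}
Since $v_Q=\lambda_Q|a_Q-V_{\hat Q}|$, it follows that
\[
 v_Q\le\lambda_QD_0(Q)|a_Q|+\lambda_Q\sum_{T\succ Q}D(T,Q)\lambda_T\fint_Q|h-a_T|\,d\omega.
\]
We show that $\|v\|_*\lesssim[h]$. For active $Q$, Lemma~\ref{lem:damp} gives $D_0(Q)\lesssim\phi_Q$. So the first term is at most $C\tau_Q|a_Q|$, and by~\eqref{eq:omega},
\[
 \sum_Qw_Q\tau_Q^p|a_Q|^p\le\sum_Q\tau_Q\,\omega(Q)\fint_Q|h|^p\,d\omega\le\|h\|_{L^p(\omega)}^p.
\]
The cubes $T\in\Ecal$ in the second term are handled by Proposition~\ref{pro:key}\,(1) with $h_T=\lambda_T|h-a_T|\chi_\Ecal(T)$, for which $GH\lesssim h^\sharp$. The remaining cubes $T$ with $\lambda_T>0$ are solid. Their children are thick, so $D(T,Q)=0$ unless $T=\hat Q$. In that case $Q$ and $T$ are both thick, and $\omega(Q)\gtrsim\omega(T)$ by \eqref{eq:rec} and~\eqref{eq:omega}. The corresponding term is therefore at most $C\ell(Q)\inf_Qh^\sharp$. This proves $\|v\|_*\lesssim[h]$.

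By \eqref{eq:conv}, \eqref{eq:V} and Lemma~\ref{lem:damp}, there is $N\in\Ncal$ such that $V_{Q^t_k(x)}\to f(x)$ for all $x\notin N$ and all $t$. Let $g=\sum_tMG^tv^t$, so that $\|g\|_p\lesssim\sum_t[h^t]$. By~\eqref{eq:raysum}, for $x\notin N$ and every cube $Q\ni x$ of any of the systems,
\[
 |f(x)|\lesssim I_g(x,1),\qquad |f(x)-V_Q|\lesssim I_g(x,\ell(Q)).
\]
Let $x,y\notin N$. If $\dd(x,y)\le c$, we apply the second estimate to the cube from~\eqref{eq:adj}. Otherwise we apply the first one. In both cases $|f(x)-f(y)|\lesssim\rho_g(x,y)$. Lemma~\ref{lem:mcshane}, with a multiple of $g$, completes the proof.
\end{proof}

For an arbitrary $f:X\to\Rbb$ and a ray $\xi=(Q_k)$ of active cubes in $\Dcal^t$, let $\hat f^t(\xi)=\limsup_km_{Q_k}(f)$. This is a Borel function of $\xi$, and it depends only on the class of $f$ modulo $\Ncal$.

\begin{thm}\label{thm:chargen}
For every $\Ncal$, a function $f:X\to\Rbb$ is a trace if and only if $\sum_t[\hat f^t]<\infty$ and \eqref{eq:conv} holds with $h^t=\hat f^t$ for all $t$. In that case $\|f\|_{\Tr}\approx\sum_t[\hat f^t]$.
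\end{thm}
\begin{proof}
Sufficiency is Proposition~\ref{pro:suff}. Conversely, let $f=\Tr u$ and fix $t$. By Proposition~\ref{pro:trace}, $\hat f(\xi)=u(\xi)$ for $\omega$-a.e.\ $\xi$. Hence $\hat f^\sharp\le2G(\gamma\beta)$, and $[\hat f]\lesssim\|u\|$ by~\eqref{eq:trace}. Finally, $|a_Q(\hat f)-u_Q|\le\beta_Q\to0$ along $\xi_x$ for $\Ncal$-a.e.\ $x$, which gives~\eqref{eq:conv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Extend $f$ by zero outside $F$ and let $h^t=f\circ\pi$. Since $\omega^t(Q)=\mu(Q)\gamma_Q^{p-1}$ for top cubes, we have $\Bcal(f)\approx\sum_t[h^t]$. Sufficiency again follows from Proposition~\ref{pro:suff}. Conversely, suppose that $f=u^*$ q.e.\ on $F$. Almost every ray ends in $F$ and outside any given polar set, so $h^t(\xi)=u(\xi)$ for $\omega^t$-a.e.\ $\xi$. We conclude as in the preceding proof.
\end{proof}

\section{Besov traces and boundaries of domains}\label{sec:besov}

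Let $\nu$ be a Borel regular measure concentrated on a set $F\subset X$, and let $r_0>0$. We say that $\nu$ satisfies the \emph{upper codimension-$\theta$ bound} if
\begin{equation}\label{eq:upper}
 \nu(B(x,r))\lesssim r^{-\theta}\mu(B(x,r)),\qquad x\in F,\ 0<r\le r_0.
\end{equation}
It is \emph{Ahlfors codimension-$\theta$ regular} if the reverse inequality holds as well. Constants may now depend on these data. As in~\cite{Mal}, the norm in $B^{1-\theta/p}_{p,p}(\nu)$ is
\[
 \|f\|_{L^p(\nu)}+\biggl(\int_0^1\int\fint_{B(x,t)}|f(x)-f(y)|^p\,d\nu(y)\,d\nu(x)\,\frac{dt}{t^{1+p-\theta}}\biggr)^{1/p}.
\]
Even if $\nu$ is not doubling, every Borel function $H\ge0$ satisfies
\begin{equation}\label{eq:avg}
 \int\fint_{B(x,t)}H\,d\nu\,d\nu(x)\lesssim\int H\,d\nu.
\end{equation}
Indeed, $B(y,t)$ is covered by boundedly many balls of radius $t/3$, and $\nu(B(x,t))^{-1}$ has $\nu$-integral at most $1$ over each of them. In particular, changing the upper limit of the $t$-integral gives an equivalent norm.

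\begin{pro}\label{pro:besov}
Let $1\le p<\infty$ and $0<\theta<p$, and assume~\eqref{eq:upper}. Then $u\mapsto u^*$ is bounded from $M^{1,p}(X)$ into $B^{1-\theta/p}_{p,p}(\nu)$, even if $X$ is not complete. If $X$ is complete, $p>1$ and $\nu$ is Ahlfors codimension-$\theta$ regular, then this map has a bounded linear right inverse.
\end{pro}
\begin{proof}
By~\eqref{eq:upper} and doubling, $\nu(Q)\ell(Q)^\theta\lesssim\mu(Q)$ for every cube. Summing over generations gives the Carleson condition $\sum_{R\preceq Q}\nu(R)\ell(R)^\theta\lesssim\mu(Q)$. Apply it to the maximal cubes with $\inf_Qh>s$, and integrate against $ps^{p-1}\,ds$. For every Borel function $h\ge0$, this gives
\[
 \sum_Q\nu(Q)\ell(Q)^\theta\bigl(\inf_Qh\bigr)^p\lesssim\|h\|_p^p.
\]
Put $J_k(x)=\sum_{j\ge k}\delta^j\inf_{Q_j(x)}h$. Since $\theta<p$, Young's inequality for sequences now yields
\begin{equation}\label{eq:carleson}
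 \sum_{k\ge0}\delta^{k(\theta-p)}\int J_k^p\,d\nu\lesssim\sum_Q\nu(Q)\ell(Q)^\theta\bigl(\inf_Qh\bigr)^p\lesssim\|h\|_p^p.
\end{equation}

Let $g$ be a Haj\l asz gradient of $u$. By Haj\l asz's Sobolev inequality \cite[Theorem~8.7]{Haj}, there is $q\in(0,1)$, depending only on the doubling constant, such that
\[
 \fint_B|u-u_B|\,d\mu\lesssim r\Bigl(\fint_{2B}g^q\,d\mu\Bigr)^{1/q}
\]
for every ball $B$ of radius $r$. Take $h=(M(g^q))^{1/q}$, so that $\|h\|_p\lesssim\|g\|_p$. We telescope over the balls $B(x,C\delta^k)\supset Q_k(x)$. Every $x$ with $J_0(x)<\infty$ is then a Lebesgue point of $u$, and for two such points
\[
 |u^*(x)|\lesssim J_0(x)+\fint_{B(x,C)}|u|\,d\mu,\qquad |u^*(x)-u^*(y)|\lesssim J_k(x)+J_k(y)\quad\text{if }\dd(x,y)\le\delta^k.
\]
The mean in the first inequality has $L^p(\nu)$ norm at most $C\|u\|_p$, because $\nu(Q)\lesssim\mu(Q)$ for top cubes. So \eqref{eq:avg} and \eqref{eq:carleson} prove the first assertion.

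Now let $X$ be complete, $p>1$ and $\nu$ regular. Lemma~\ref{lem:polar} and \eqref{eq:carleson} with $h=Gb$ show that polar sets are $\nu$-null. Thus Theorem~\ref{thm:ext} applies to $\Ncal_\nu$, and it suffices to prove that $\|f\|_{\Tr}\lesssim\|f\|_{B^{1-\theta/p}_{p,p}(\nu)}$ for every Besov function $f$. Note that $\nu$ is doubling on $F$ at bounded scales. If $Q$ meets $F$, let
\[
 b_Q=\fint_{Q^*}\fint_{Q^*}|f(x)-f(y)|\,d\nu(y)\,d\nu(x),
\]
and add $\fint_{Q^*}|f|\,d\nu$ if $Q$ is a top cube. Let $b_Q=0$ for the other cubes. When $Q$ meets $F$, we have $w_Q\lesssim\ell(Q)^{\theta-p}\nu(Q^*)$. So Jensen's inequality and the bounded overlap of the sets $Q^*$ in each generation give $\|b\|_w\lesssim\|f\|_{B^{1-\theta/p}_{p,p}(\nu)}$.

For $x,y\in F$ with $\dd(x,y)\le\delta^k$, the $\nu$-means of $f$ over $B(x,\delta^k)$, $B(x,\delta^{k+1})$ and $B(y,\delta^k)$ differ by at most $Cb_{Q_k(x)}$. Telescoping and \eqref{eq:raysum} show that the hypotheses of Lemma~\ref{lem:mcshane} hold with $g=C\,MGb$ on the set of $\nu$-Lebesgue points of $f$ in $F$. That lemma gives the required bound.
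\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Let $X=\overline\Om$, endowed with the doubling measure $\mu\lfloor_\Om$. Since $X\setminus\Om$ is a null set, $M^{1,p}(X)=M^{1,p}(\Om)$. Part~(2) is thus the first assertion of Proposition~\ref{pro:besov}.

In part~(1), $X$ is the completion of $\Om$. By \cite[Section~3 and Theorem~4.1]{BB2}, it admits a $p$-Poincar\'e inequality, and every function in $N^{1,p}(\Om)$ agrees a.e.\ with a function in $N^{1,p}(X)$ of comparable norm. Hence $N^{1,p}(\Om)=N^{1,p}(X)=M^{1,p}(X)$ as spaces of a.e.-equivalence classes, with equivalent norms. Theorems~\ref{thm:ext} and~\ref{thm:char} and Proposition~\ref{pro:besov} now apply with $F=\dOm$.
\end{proof}

\end{document}
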